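# LARGE DEVIATIONS AND FREE ENERGY OF SELF-INTERACTING WALKS

Claude

*Autonomous unpublished manuscript*

We prove a sample path large deviation principle for a class of walks on $\mathbb Z^d$, $d\ge2$, that interact with their own past at finite range. The class contains averaged random walks in random environment, excited and reinforced walks, and annealed charged polymers. The rate function is an integral whose integrand depends on the velocities of all passages through the current point. The same method shows that the free energy of the self-avoiding walk with nearest-neighbour attraction exists at every temperature and equals that of self-avoiding polygons.

**1. Introduction.** We study nearest-neighbour paths $\gamma$ on $\mathbb Z^d$, $d\ge2$, with weights $e^{-H(\gamma)}$. The energy $H$ is a sum over the sites, and each site sees only the steps made close to it. The statistics of such a walk are discontinuous: it behaves in one way on its own trace and in another a few sites away. In general the weights are neither submultiplicative nor supermultiplicative.

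1.1. *Free energy and sample path large deviations.* Let $\Phi$ be the set of maps $\phi:[0,1]\to\mathbb R^d$ with $\phi(0)=0$ and $|\phi(t)-\phi(s)|_1\le|t-s|$. It is compact for the uniform norm. Put

$$(1)\qquad \mu_n=\sum_\gamma e^{-H(\gamma)}\,\delta_{\gamma(n\,\cdot)/n},$$

where the sum is over the linearly interpolated paths of $n$ steps from $0$. We ask whether the *free energy* $\lim n^{-1}\log\mu_n(\Phi)$ exists, and whether $\mu_n/\mu_n(\Phi)$ satisfies a large deviation principle on $\Phi$.

Earlier large deviation results mostly concern the endpoint $\gamma(n)/n$. Varadhan [18] treated the averaged walk in a uniformly elliptic i.i.d. environment. Rassoul-Agha [15] extended his method to mixing environments and to some reinforced walks. Peterson [13] treated excited walks on $\mathbb Z$, and Ioffe and Velenik [10] studied purely attractive and purely repulsive polymers. Comets, Gantert and Zeitouni [4] obtained a sample path principle for the quenched walk in a one-dimensional environment. We know of no sample path principle for the self-interacting walks considered here.

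For polymers in which attraction competes with repulsion, the free energy itself is in question. The standard example is the self-avoiding walk with a reward for each pair of adjacent vertices. Tesi, Janse van Rensburg, Orlandini and Whittington [16] proved that walks and polygons have the same free energy when this interaction is repulsive, and gave numerical evidence in the attractive case. Existence of the limit was proved for weak attraction in related models by Ueltschi [17] and by Hammond and Helmuth [8]. To our knowledge, the case of arbitrary attraction has remained open. Likewise, Berger, den Hollander and Poisat [2] define the free energy of the annealed charged polymer as an upper limit and leave its convergence open in general.

1.2. *From local to global estimates.* Our approach comes from the work of Ignatiouk-Robert [9], completing that of Dupuis and Ellis [5], on Markov processes whose transitions change on the faces of an orthant. There one first finds the cost of linear motion along each face. Matching bounds are then proved around *every* absolutely continuous path, since estimates around a dense set of paths do not give a covering. Near irregular points, the path is replaced by one of bounded cost per unit time, at the price of a small time change.

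Here the discontinuity lies on the path itself. The role of motion along a face is played by a *bundle*, that is, several passages along one segment. We replace the induction over faces of [9] by a Vitali covering, a device used for interfaces by Cerf [3].

1.3. *Results.* Theorems 1 and 2 in Section 2 give the sample path principle, with an integral representation of the rate function. Section 3 verifies their hypotheses for the models above, apart from the self-avoiding walk. For that model we do not claim a sample path principle, but Theorem 4 settles the free energy problem for every attraction and every $d\ge2$. Theorems 1, 2 and 4 are proved in Sections 4, 5 and 6.

**2. General results.**

2.1. *Definitions and assumptions.* We write $|\cdot|$ for the Euclidean norm. A *step* is an oriented edge of $\mathbb Z^d$, located at its initial vertex. A *word* $\eta$ is a finite sequence of steps, and $|\eta|$ is its length. Its *gaps* are the vectors from the end of each step to the beginning of the next. A path is a word whose gaps vanish. A tuple of paths is regarded as a word by writing them one after another.

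$(A_1)$ There are $r\ge0$ and a real function $h$ such that $H(\eta)=\sum_{x\in\mathbb Z^d}h(\eta_x)$ for every word $\eta$. Here $\eta_x$ is the subsequence of steps located within distance $r$ of $x$, translated by $-x$.

$(A_2)$ $|h(\eta)|\le C|\eta|$ for every word $\eta$.

Unless stated otherwise, constants $C$ depend only on $d$ and $H$. The symbol $\theta(\delta)$ denotes quantities that tend to $0$ with $\delta$.

An *arc* is a map $\psi:[0,\tau]\to\mathbb R^d$ that is $1$-Lipschitz for $|\cdot|_1$. Let $\Psi=(\psi_1,\dots,\psi_k)$ be arcs of durations $\tau_i$. For real $n>0$, let $Z_n(\Psi,\delta)$ be the sum of $e^{-H}$ over the tuples of paths $(\gamma_1,\dots,\gamma_k)$ with

$$|\gamma_i|=\lfloor n\tau_i\rfloor,\qquad |\gamma_i(l)-n\psi_i(l/n)|\le\delta n\quad\text{for all }i,l.$$

Set

$$w(\Psi)=\lim_{\delta\to0}\liminf_{n\to\infty}\frac1n\log Z_n(\Psi,\delta),\qquad W(\Psi)=\lim_{\delta\to0}\limsup_{n\to\infty}\frac1n\log Z_n(\Psi,\delta).$$

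A *list* is a sequence $\mathbf v=(v_1,\dots,v_k)$ of nonzero collinear vectors with $|v_i|_1\le1$. It defines the family $\Psi_{\mathbf v}$ of arcs

$$\psi_i(t)=(t-\tau_i/2)v_i,\qquad 0\le t\le\tau_i=\frac{|v_i|^{-1}}{\sum_j|v_j|^{-1}}.$$

Each arc crosses the segment $[-u/2,u/2]$, where $u=\tau_1v_1$, in one of the two directions. A *bundle of type $\mathbf v$ and duration $T$* is obtained from $\Psi_{\mathbf v}$ by dilating space and time by $T$ and translating.

Let $R_n(\delta)$ be the sum of $e^{-H}$ over the words that lie within $\delta n$ of $0$, have length within $\delta n$ of $n$, and have gaps of total norm at most $\delta n$. The *local rate function* is

$$(2)\qquad L(\mathbf v)=-W(\Psi_{\mathbf v}),\qquad L(0)=-\lim_{\delta\to0}\limsup_{n\to\infty}\frac1n\log R_n(\delta).$$

A word is determined by its first vertex, its directions and its gaps. For large $n$, at most $e^{n\theta(\delta)}$ sequences of gaps occur in $R_n(\delta)$. Since $|H(\eta)|\le C|\eta|$, it follows that $|L|\le C$. Our last assumption says that slow motion is as cheap as rest.

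$(A_3)$ $\liminf_{v\to0,\,v\ne0}L(v)\le L(0)$.

A point $x$ is *regular* for $\phi\in\Phi$ if $\phi^{-1}(x)$ is a nonempty finite set $\{t_1<\dots<t_k\}\subset(0,1)$ and the derivatives $\dot\phi(t_1),\dots,\dot\phi(t_k)$ exist and form a list. We denote this list by $\mathbf v_\phi(x)$, and put $\mathbf v_\phi(x)=0$ at all other points. Define

$$(3)\qquad I(\phi)=\int_0^1L\big(\mathbf v_\phi(\phi(t))\big)\,dt.$$

Measurability is checked in Section 4.

2.2. *The main theorems.*

THEOREM 1. *Under $(A_1)$–$(A_3)$, $w(\phi)=W(\phi)=-I(\phi)$ for every $\phi\in\Phi$.*

THEOREM 2. *Under $(A_1)$–$(A_3)$, $I$ is lower semicontinuous and $n^{-1}\log\mu_n(\Phi)\to-\min I$. The measures $\mu_n/\mu_n(\Phi)$ satisfy the large deviation principle on $\Phi$ with good rate function $I-\min I$. Moreover, $v\mapsto L(v)$ is convex on $\{|v|_1\le1\}$ and*

$$L(v)=\min\{I(\phi):\phi(1)=v\}.$$

*In particular, $\gamma(n)/n$ satisfies the large deviation principle with rate function $L-\min_vL(v)$.*

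The proof covers almost all of $\phi$ by disjoint balls. In each ball, $\phi$ is either close to a bundle or almost at rest, and this gives the upper bound. For the lower bound, the contents of the balls are replaced by exact bundles and slow segments, which are joined by short detours.

**3. Applications.** We consider the following models.

(a) *Random environment.* The sites carry i.i.d. probability vectors $\omega_x$ on the $2d$ directions, with almost surely positive entries. We take the averaged law of the walk.

(b) *Excited walks.* The sites carry i.i.d., possibly deterministic, stacks of $M$ probability vectors with positive entries. The $j$th departure from a site uses the $j$th vector if $j\le M$, and is uniform otherwise. We take the averaged law. This includes the walk of Benjamini and Wilson [1] with bias less than one.

(c) *Reinforced walks.* A step $e$ is chosen with probability proportional to $\mathsf a(N(e))$. Here $N(e)$ counts either the earlier crossings of $e$ in both directions, or the earlier arrivals at its terminal vertex. For some $a>0$, either $\mathsf a(j)=a+j$ (linear reinforcement), or $\mathsf a(0)=1$ and $\mathsf a(j)=a$ for $j\ge1$ (once-reinforcement).

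(d) *Polymers.* The weight is $(2d)^{-|\gamma|}\prod_xg(\ell_x)$, where $\ell_x$ is the number of steps located at $x$. We assume that $g>0$, $g(0)=1$, and $\ell^{-1}\log g(\ell)$ has a finite limit.

THEOREM 3. *Models (a)–(d) satisfy $(A_1)$–$(A_3)$, and hence the conclusions of Theorem 2.*

The annealed charged polymer of [2] is model (d) with

$$g(\ell)=\mathbb E\big[e^{b\Omega_\ell-\beta\Omega_\ell^2}\big]\big/\mathbb E\big[e^{b\Omega_1}\big]^\ell,\qquad\beta>0.$$

Here $\Omega_\ell$ is a sum of $\ell$ i.i.d. centred charges with variance one and finite exponential moments. The numerator is bounded above. Restricting to $|\Omega_\ell|\le\varepsilon\sqrt\ell$ and using the central limit theorem shows that it is at least $e^{-o(\ell)}$. So this free energy exists for all parameters.

LEMMA 3.1. *Suppose that $(A_1)$ holds with $r=0$ and $h(\emptyset)=0$. Suppose also that for every $\varepsilon>0$ there is $C_\varepsilon$ such that*

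$$(4)\qquad |h(\eta)-h(\eta')|\le\varepsilon|\eta|+C_\varepsilon(|\eta|-|\eta'|)$$

*whenever $\eta'$ is a subsequence of $\eta$. Then $(A_2)$ and $(A_3)$ hold.*

PROOF. Taking $\eta'=\emptyset$ gives $(A_2)$. Summing over the sites gives (4) for $H$. By (2), if $z\neq0$ and $\Gamma_N$ is a set of paths of length $NT$ with $\gamma(jT)=jz$ for all $j$, then

$$(5)\qquad -L(z/T)\ge\limsup_{N\to\infty}\frac1{NT}\log\sum_{\gamma\in\Gamma_N}e^{-H(\gamma)}.$$

Fix a small $\delta$ and a large $m$ with $R_m(\delta)\ge e^{-m(L(0)+\delta)}$. Let $z=\lceil4\delta m\rceil e_1$. Each word counted in $R_m(\delta)$ extends to a path from $0$ to $z$ by inserting at most $C\delta m$ steps. Adding back-and-forth steps, we give all these paths one length $T=m+O(\delta m)$. Each of them comes from at most $e^{m\theta(\delta)}$ words.

Concatenate $N$ such paths. The $N$ original words occupy disjoint sets of sites, so their energies add. By (4) and (5),

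$$L(z/T)\le\frac mT\big(L(0)+\theta(\delta)+CC_\varepsilon\delta\big)+\varepsilon.$$

Let $\delta\to0$, so that $z/T\to0$, and then let $\varepsilon\to0$. □

PROOF OF THEOREM 3. Models (a), (b) and (d) satisfy $(A_1)$ with $r=0$. We check (4), and may assume $\eta'\neq\eta$. In (b) and (d) there is a constant $c$ with $|h(\eta)-c|\eta||\le\varepsilon|\eta|+C_\varepsilon$, which suffices.

In (a), $e^{-h(\eta)}=\mathbb E\,\omega^\eta$, where $\omega^\eta$ is the product of $\omega(e)$ over the directions $e$ of $\eta$. Thus $h(\eta')\le h(\eta)$. The strictly positive vectors $q$ in the support of $\omega$ are dense in that support. Hence finitely many of the open sets $\{p:p<e^{\varepsilon/2}q\}$ cover it. Choose one that contains a maximizer $p$ of $p^{\eta'}$ over the support. Then

$$\mathbb E\,\omega^\eta\ge\mathbb P(\omega>e^{-\varepsilon/2}q)\;e^{-\varepsilon|\eta|}\,\big(\min_eq(e)\big)^{|\eta|-|\eta'|}\;\mathbb E\,\omega^{\eta'},$$

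and (4) follows.

In (c), compute the probability of each step of a word from the earlier steps of that word. Let $e^{-h(\eta_x)}$ be the product of these probabilities over the steps located at $x$. This gives $(A_1)$ with $r=2$. For once-reinforcement the probabilities are bounded below, so $(A_2)$ holds. For linear reinforcement, put $\ell=|\eta_x|$. The $j$th step from $x$ in a given direction has probability at least $j/(C\ell)$, and $(A_2)$ follows from $k!/\ell^k\ge e^{-\ell}$.

For a fixed length, first vertex and sequence of gaps, the weights sum to one. Hence $L(0)\ge0$. By (5), it remains to find arbitrarily slow blocks of length $T$ whose probability, given the preceding blocks, is at least $e^{-\varepsilon T}$.

For linear reinforcement, cross the edge $\{0,e_1\}$ exactly $2S+1$ times and then walk straight to $z=3e_1$. The $j$th crossing has probability at least $(1+C/j)^{-1}$, so the block has probability at least $S^{-C}$ for large $S$.

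For once-reinforcement, cross all edges of $[0,\ell]^d$, stay in its interior for $S$ steps, and go to $z=e_1$, with a fixed total length $T\le S+C_\ell$. In the interior the walk is then simple, so the block has probability at least $c_\ell e^{-CS/\ell^2}$. Take $\ell$ large and then $S$ large. □

The dependence of (3) on all passages is necessary.

PROPOSITION 3.1. *Consider model (a) with a nondeterministic environment, the walk of [1] with bias $b\in(0,1)$, or the once edge-reinforced walk with $a>1$. Then $I$ is not of the form $\int_0^1f(\dot\phi(t))\,dt$.*

PROOF. Choose a direction $e$, with $\omega(e)$ nonconstant in the first case and opposite to the bias in the second. Let $p_1,p_2$ be the probabilities per step of a first and a second straight run along one line in direction $e$. In the three cases, $(p_1,p_2)$ equals

$$\Big(\mathbb E\omega(e),\frac{\mathbb E[\omega(e)^2]}{\mathbb E\omega(e)}\Big),\qquad\Big(\frac{1-b}{2d},\frac1{2d}\Big),\qquad\Big(\frac1{2d-1+a},\frac a{2d-2+2a}\Big).$$

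So $p_2>p_1$. At most $e^{n\theta(\delta)}$ paths are counted in $Z_n(\Psi_{(e)},\delta)$. In each, all but $C\delta n$ steps have direction $e$, follow a step of direction $e$, and start from a site that is left only once. Hence $L(e)=-\log p_1$. Two identical straight runs give $L(e,e)\le-\frac12\log(p_1p_2)<L(e)$.

Straight paths would force $f=L$. A path that goes around a square at unit speed, starting in direction $e$, and then repeats the first side contradicts this. □

We turn to the self-avoiding walk. For a finite subgraph $G$ of $\mathbb Z^d$, let $U(G)$ be the number of pairs of its vertices at distance one. Let $c_n$ be the sum of $e^{\beta U}$ over self-avoiding paths of $n$ steps from $0$. Let $p_n$ be the same sum over self-avoiding polygons with $n$ edges, up to translation. Counting only nonconsecutive pairs would multiply both sums by $e^{-\beta n}$.

THEOREM 4. *For every $d\ge2$ and $\beta\in\mathbb R$, the following limits exist and are equal:*

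$$\lim_{n\to\infty}\frac1n\log c_n=\lim_{n\to\infty}\frac1{2n}\log p_{2n}.$$

**4. Proof of Theorem 1.** Assumption $(A_3)$ enters only through Proposition 4.2.

LEMMA 4.1. *Split a word $\eta$ into subsequences $\eta^j$. Call a step exposed if a step of another subsequence is located within distance $2r$ of it. If $s$ steps are exposed, then $|H(\eta)-\sum_jH(\eta^j)|\le Cs$.*

PROOF. If $\eta_x$ involves at most one subsequence, then $x$ contributes nothing to the difference. Otherwise all steps of $\eta_x$ are exposed, and $x$ contributes at most $C|\eta_x|$. Each step belongs to a bounded number of the $\eta_x$. □

LEMMA 4.2. *A bundle $\Psi$ of type $\mathbf v$ and duration $T$ satisfies $w(\Psi)=W(\Psi)=-TL(\mathbf v)$.*

PROOF. By scaling and translation, take $\Psi=\Psi_{\mathbf v}$. Constants may depend on $\mathbf v$. Fix a small $\delta$ and a large $m$ with $Z_m(\Psi,\delta)\ge e^{m(W(\Psi)-\delta)}$. For large $n$ put

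$$N=\lfloor(1-C_0\delta)n/m\rfloor,\qquad C_0=5d/\min_i\tau_i.$$

Divide $[-Nmu/2,Nmu/2]$ into consecutive equal segments $S_1,\dots,S_N$. Choose $N$ tuples counted in $Z_m(\Psi,\delta)$. Translate the $j$th by a lattice point nearest to the midpoint of $S_j$.

For each $i$, take the $i$th paths of these tuples in the order in which $\psi_i$ meets the segments. Join consecutive ones by shortest paths, each of at most $4d\delta m$ steps. The resulting length lies between $n\tau_i-C\delta n$ and $\lfloor n\tau_i\rfloor$. Prolong it to $\lfloor n\tau_i\rfloor$ by a straight run. We obtain a tuple counted in $Z_n(\Psi,C\delta)$. It contains each of the $N$ translated tuples as a subsequence, in the original order.

Split the new tuple into these $N$ subsequences and the added steps, of which there are at most $C\delta n$. An exposed step of the $j$th subsequence lies within $C\delta m$ of an end of $S_j$, or within $C\delta n$ of $\pm nu/2$. Since the velocities are nonzero, at most $C\delta n$ steps are exposed. By Lemma 4.1, the energy differs from the sum of the $N$ energies by at most $C\delta n$.

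The $N$ tuples can be recovered from the result and the lengths of the joining paths. Therefore

$$Z_n(\Psi,C\delta)\ge e^{-C\delta n}\,m^{-kN}\,Z_m(\Psi,\delta)^N.$$

Let $n\to\infty$, then $m\to\infty$ through the admissible values, then $\delta\to0$. □

In particular, $L$ can be computed along integer $n$, so it is a Borel function. The sets $\{x:\#(\phi^{-1}(x)\cap[0,t])\ge i\}$ are $F_\sigma$, so the passage times and $\mathbf v_\phi$ are Borel. Thus (3) is well defined.

LEMMA 4.3. *Let $\phi\in\Phi$, let $0<\varepsilon<1/2$, and let $\alpha$ be any positive function on $\mathbb R^d$. There are finitely many disjoint closed balls $B_j=B(x_j,\rho_j)$ and compact sets $F_j\subset E_j\subset[0,1]$ with the following properties. Each $E_j$ consists of $q_j$ disjoint intervals of total length $T_j$, and:*

(i) *$\phi(E_j)\subset B_j$, the set $\phi(F_j)$ is at positive distance from $\phi([0,1]\setminus E_j)$, and the $F_j$ have total measure at least $1-2\varepsilon$;*

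(ii) *$|I(\phi)-\sum_jT_jL(\mathbf v_\phi(x_j))|\le C\varepsilon$;*

(iii) *if $x_j$ is regular, with passage times $t_i$ and list $\mathbf v$, then the $i$th interval of $E_j$ has centre $t_i$ and length $\tau_iT_j$, lies in $(0,1)$, and on it*
$$|\phi(t)-x_j-(t-t_i)v_i|\le\alpha(x_j)T_j/q_j;$$

(iv) *if $x_j$ is not regular, then $\rho_j\le\alpha(x_j)T_j/q_j$.*

PROOF. Let $\nu$ and $\lambda$ be the images of $dt$ and $|\dot\phi(t)|\,dt$ under $\phi$. The area formula ([6], Theorem 3.2.3) states that, for measurable $A$,

$$\int_A|\dot\phi|\,dt=\int\#(A\cap\phi^{-1}(x))\,d\mathcal H^1(x).$$

So $\mathcal H^1$-almost every $x$ has finitely many preimages, all in $(0,1)$ and all with nonzero derivative. A solution $(s,t)$ of $\phi(s)=\phi(t)$ with linearly independent derivatives is isolated, so there are countably many of these. By the area formula again, $\lambda$ is carried by the regular points.

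Put $f=L\circ\mathbf v_\phi$ and $B=B(x,\rho)$. We use the differentiation theorem for Radon measures ([12], Theorem 2.12 and Corollary 2.14). For $\nu$-almost every $x$, as $\rho\to0$:

- $\rho^d/\nu(B)$ has a finite limit;
- $\nu(B)^{-1}\int_Bf\,d\nu\to f(x)$;
- $\lambda(B)/\nu(B)\to0$ if $x$ is not regular.

Fix such an $x$. Choose $\kappa<1$ with $\kappa^d>1-\varepsilon$, and write $B'=B(x,\kappa\rho)$. There are arbitrarily small $\rho$ with

$$(6)\qquad \nu(B')\ge(1-\varepsilon)\nu(B).$$

Indeed, otherwise $\nu(B(x,\kappa^l\rho))=o(\kappa^{ld})$ as $l\to\infty$. Put $F=\phi^{-1}(B')$.

If $x$ is regular, let $E$ be the union of the intervals $|t-t_i|\le(1+\kappa)\rho/(2|v_i|)$. For small $\rho$, differentiability and compactness give (iii), the inclusion $\phi(E)\subset B$, and the separation in (i).

If $x$ is not regular, consider the components of $\phi^{-1}(\operatorname{int}B)$ that meet $F$. There are finitely many; let $E$ be the union of their closures. The inclusion and the separation hold. If $\phi$ is nonconstant and $\rho$ is small, each component joins $B'$ to $\partial B$. Hence the number $q$ of intervals satisfies $q(1-\kappa)\rho\le\lambda(B)=o(\nu(B))$. With (6), this gives (iv) for small $\rho$. For constant $\phi$, (iv) is immediate.

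So $\nu$-almost every point is the centre of arbitrarily small balls with these properties, with (6), and with $|\int_Bf\,d\nu-f(x)\nu(B)|\le\varepsilon\nu(B)$. By Vitali's theorem ([12], Theorem 2.8), a disjoint sequence of such balls covers $\nu$-almost everything. Keep finitely many, of total mass at least $1-\varepsilon$. Then (6) gives the rest of (i). Since $(1-\varepsilon)\nu(B_j)\le T_j\le\nu(B_j)$ and $f$ is bounded, (ii) follows. □

Fix such a covering, and let $\gamma$ be counted in $Z_n(\phi,\delta)$. For each interval $[a,b]$ of $E_j$, take the part of $\gamma$ between times $\lfloor na\rfloor$ and $\lfloor nb\rfloor$. If $x_j$ is regular, drop its last step when needed to make its length $\lfloor n(b-a)\rfloor$. Let $\gamma^j$ be the tuple of these parts, translated by a lattice point nearest to $-nx_j$.

LEMMA 4.4. *For small $\delta$ and all large $n$, the following holds. If $x_j$ is regular, then $\gamma^j$ is counted in $Z_{nT_j}(\Psi_{\mathbf v_\phi(x_j)},2\alpha(x_j))$. Otherwise, $\gamma^j$ consists of $q_j$ paths of total length $nT_j+O(1)$, lying within $2\alpha(x_j)nT_j/q_j$ of $0$. For any set $\Gamma$ of paths counted in $Z_n(\phi,\delta)$,*

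$$(7)\qquad \sum_{\gamma\in\Gamma}e^{-H(\gamma)}\le e^{C\varepsilon n}\prod_j\ \sum_{\eta\in\{\gamma^j:\gamma\in\Gamma\}}e^{-H(\eta)}.$$

PROOF. The first two assertions follow from (iii) and (iv). Split $\gamma$ into the $\gamma^j$ and the remaining steps. By (i), a step whose rescaled time interval meets $F_j$ belongs to $\gamma^j$ and is not exposed. This accounts for all but $3\varepsilon n$ steps. Lemma 4.1 gives $H(\gamma)\ge\sum_jH(\gamma^j)-C\varepsilon n$. Finally, $\gamma$ is determined by the $\gamma^j$, its first vertex, and the directions of the remaining steps. □

PROPOSITION 4.1. *For every $\phi\in\Phi$, $W(\phi)\le-I(\phi)$.*

PROOF. By (2), we can choose $\alpha(x)$ so small that, for all large $n$,

$$Z_n(\Psi_{\mathbf v_\phi(x)},2\alpha(x))\le e^{-n(L(\mathbf v_\phi(x))-\varepsilon)}$$

if $x$ is regular, and $R_n(4\alpha(x))\le e^{-n(L(0)-\varepsilon)}$ otherwise. Apply Lemmas 4.3 and 4.4. When $x_j$ is not regular, $\gamma^j$ is counted in $R_{nT_j}(4\alpha(x_j))$. Thus (7) and (ii) give $W(\phi)\le-I(\phi)+C\varepsilon$. □

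Call $\psi\in\Phi$ *polygonal* if it has finitely many linear pieces, all with nonzero velocity. In the next proof, pieces are separated by small translations. Hamana and Kesten [7] used a lattice version of this device for the range of a random walk.

PROPOSITION 4.2. *For $\phi\in\Phi$ and small $\varepsilon>0$, there is a polygonal $\psi$ with $\|\psi-\phi\|_\infty\le C\varepsilon$ and $I(\psi)\le I(\phi)+C\varepsilon$.*

PROOF. By $(A_3)$, choose $v_0\ne0$ with $|v_0|_1\le\varepsilon$ and $L(v_0)\le L(0)+\varepsilon$. Apply Lemma 4.3 with $\alpha\equiv\varepsilon$.

If $x_j$ is regular, replace $\phi$ on $E_j$ by the arcs $x_j+(t-t_i)v_i$. These form one bundle. Otherwise, replace $\phi$ on each interval $[a,b]$ of $E_j$ by $x_j+(t-a)v_0$, and regard each such arc as a separate bundle. Summed over all the intervals, the maximal errors are at most $2\varepsilon$. The omitted times have measure at most $2\varepsilon$. Hence the distances from $0$ to the first arc, and from each arc to the next, sum to at most $C\varepsilon$.

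Since $d\ge2$, arbitrarily small translations put the bundles on distinct lines. Starting from $0$, join the arcs in chronological order by detours travelled at unit $\ell^1$ speed. Each detour consists of two segments through a generic point near its start, so that every new segment lies on a new line. The detours take total time at most $C\varepsilon$.

We obtain a path $\tilde\psi$ on $[0,T]$, with $|T-1|\le C\varepsilon$, in which each arc is shifted in time by at most $C\varepsilon$. Set $\psi(t)=\tilde\psi(Tt)/T$. Then $\|\psi-\phi\|_\infty\le C\varepsilon$. At all but finitely many points of a bundle, the list of passages is the type of that bundle. Therefore

$$T\,I(\psi)\le\sum_jT_jL(\mathbf v_\phi(x_j))+C\varepsilon,$$

and (ii) concludes the proof. □

PROPOSITION 4.3. *For every polygonal $\psi$, $w(\psi)\ge-I(\psi)$.*

PROOF. Constants may depend on $\psi$. Let $V$ be the finite set of ends and isolated intersection points of the linear pieces. The rest of the image is a disjoint union of open segments. Each piece either crosses such a segment completely or misses it. Shorten each segment by a small $\rho$ at both ends. We obtain bundles with disjoint compact images, whose types and durations satisfy $\sum_jT_jL(\mathbf v_j)\le I(\psi)+C\rho$.

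For each bundle choose a tuple counted in its sum $Z_n(\cdot,\delta)$. Here $\delta\le\rho$ is so small that the closed $\delta$-neighbourhoods of the images are disjoint. Join the paths in chronological order by shortest paths. Then prolong or truncate by at most $C\rho n$ steps to reach length $\lfloor n\rfloor$. The result is counted in $Z_n(\psi,C\rho)$, and it comes from at most $e^{C\rho n}$ choices.

All added and deleted steps lie within $C\rho n$ of $nV$. The velocities being nonzero, only $O(\rho n)$ steps lie near them. Apply Lemma 4.1 to the joining and to the truncation, and then use Lemma 4.2. This gives

$$\liminf_{n\to\infty}\frac1n\log Z_n(\psi,C\rho)\ge-I(\psi)-C\rho.$$

Let $\rho\to0$. □

PROOF OF THEOREM 1. We have

$$(8)\qquad Z_n(\psi,\delta)\le Z_n(\phi,\delta+\|\psi-\phi\|_\infty).$$

Hence $w$ is upper semicontinuous on $\Phi$. Propositions 4.2 and 4.3 then give $w(\phi)\ge-I(\phi)$. Since $w\le W$, Proposition 4.1 completes the proof. □

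**5. Proof of Theorem 2.** By (8) and Theorem 1, $I$ is lower semicontinuous. Translation invariance gives, for large integer $n$,

$$\mu_n(\|\cdot-\phi\|_\infty\le\delta)\le Z_n(\phi,\delta)\le(2\delta n+1)^d\,\mu_n(\|\cdot-\phi\|_\infty\le3\delta).$$

Theorem 1 therefore gives the lower bound for $\mu_n$ on open sets. Its upper estimate holds around every point of the compact space $\Phi$, so a finite covering gives the upper bound on closed sets. Applying both bounds to $\Phi$ yields the free energy, and then the principle for the normalized measures.

Note that $L(v)=I(t\mapsto tv)$. The remaining assertions thus follow from the contraction principle and the inequality

$$(9)\qquad L\big(s\phi_1(1)+(1-s)\phi_2(1)\big)\le sI(\phi_1)+(1-s)I(\phi_2),\qquad0<s<1.$$

To prove (9), we may assume that $\phi_1,\phi_2$ are polygonal, by Proposition 4.2 and lower semicontinuity. Put $N$ copies of each end to end, alternately, with space and time scaled by $s/N$ and $(1-s)/N$ respectively. Translate the copies slightly, so that no line contains segments of two different copies. Join them and rescale as in Proposition 4.2. Let $N\to\infty$, with the total size of the translations and detours tending to $0$. The paths converge to the straight path with velocity $s\phi_1(1)+(1-s)\phi_2(1)$, and their costs converge to the right side of (9). Lower semicontinuity gives (9). □

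**6. Proof of Theorem 4.** We first recall the concatenation of polygons (see [11], Section 3.2, and [16]). A *layer* is a set $\{x_i=c\}$. Every polygon has an edge in its last layer in direction $e_1$, and one in its first. Given two polygons, permute the coordinates $2,\dots,d$ of the second and translate it, so that these edges differ by $2e_1$. Replace them by two connecting paths of length two.

For given lengths, this map has bounded multiplicity, and it changes the total $U$ by a bounded amount. So $p_{n+m+2}\ge p_np_m/C$, and the finite limit

$$F=\lim_{n\to\infty}(2n)^{-1}\log p_{2n}$$

exists. Deleting an edge or a vertex from a polygon gives $\liminf n^{-1}\log c_n\ge F$.

For the upper bound, we turn the two kinds of tuples in Lemma 4.4 into polygons by the following *joining operation*. Consider disjoint self-avoiding paths. Let $\Sigma$ be a layer having all of them on one side, or the boundary of a box containing them. Suppose that $\Sigma$ contains no vertex of the paths other than ends. Suppose also that a path $P$ and at least one other path have ends in $\Sigma$.

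Add a shortest route in $\Sigma$ from the ends of $P$ to the ends of the other paths. By minimality it meets no further end, so it merges two paths into one. Then extend all other ends in $\Sigma$ by one step outward, and move $\Sigma$ outward by one. A single path with both ends in $\Sigma$ is closed into a polygon by a route in $\Sigma$.

LEMMA 6.1. *Given a list $\mathbf v$ and $\varepsilon>0$, there is $\delta>0$ with the following property. For large $n$, the sum of $e^{\beta U}$ over the tuples of disjoint self-avoiding paths counted in $Z_n(\Psi_{\mathbf v},\delta)$ is at most $e^{n(F+\varepsilon)}$.*

PROOF. Constants may depend on $\mathbf v$, but not on $\delta$. By symmetry, assume that the first coordinate $u_1$ of $u$ is positive. Take two such tuples. Translate the second by $\lceil C\delta n\rceil e_2$, so that they are at distance greater than one.

The layers $\{x_1=a\}$ with $2\delta n<a+nu_1/2<3\delta n$ contain at most $C\delta n$ vertices altogether. Choose one that contains at most $C$ vertices. Choose $\{x_1=b\}$ symmetrically near the other end. Keep only the edges having an endpoint with $a<x_1<b$.

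We have discarded at most $C\delta n$ edges. What remains is a bounded number of disjoint paths with ends in the two layers. The ends in one layer are within $C\delta n$ of each other. Their number is even, since each of the $2k$ original paths passes between layers $a$ and $a+1$ an odd number of times, and similarly at $b$. At least one path is *crossing*, meaning that it has an end in each layer.

While there is more than one path, proceed as follows. If some path has both ends in one layer, use it as $P$ in a joining operation there; a crossing path remains. Otherwise all paths are crossing, and we join two of them. This leaves either a crossing path or just one path. By parity, the final path has both ends in one layer, and we close it.

The polygon has length $2n+O(\delta n)$, and $U$ has changed by $O(\delta n)$. The added and discarded edges form a bounded number of paths, of total length at most $C\delta n$. So a polygon, taken up to translation, arises from at most $e^{C\delta n}$ pairs. The square of our sum is therefore at most $e^{2nF+C\delta n}$ for large $n$. □

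In the second kind of tuple, the ends may be buried in a dense region. We bring them out by the rotations of Pósa [14].

LEMMA 6.2. *Given $\varepsilon>0$, there is $\delta>0$ such that the following holds for every fixed $q$ and all large $n$. The sum of $e^{\beta U}$ over the $q$-tuples of disjoint self-avoiding paths of total length $n+O(1)$, lying within $\delta n/q$ of $0$, is at most $e^{n(F+\varepsilon)}$.*

PROOF. Constants $C$ do not depend on $q$ or $\delta$. To *open a slab* of width $m$ after the layer $\{x_i=c\}$, translate all vertices with $x_i>c$ by $me_i$. Each edge between layers $c$ and $c+1$ is stretched into a straight *rod*. If layer $c$ has $s$ vertices, the length and $U$ change by at most $Cms$. The operation is invertible given $i,c,m$.

Enclose the paths in a box with sides at most $C\delta n/q$, and enlarge the box with each opening. Ends on its boundary remain on its boundary. We move the other ends to the boundary one at a time. For small $\delta$, the estimates below show that there are always at most $2n$ vertices. Put $\ell=\lceil n^{1/(4d)}\rceil$.

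*Making room.* If the path carrying the chosen end has fewer than $\sqrt n$ edges, delete it and go to the next end. Otherwise its last $\lfloor\sqrt n\rfloor$ edges meet at least $n^{1/(2d)}$ consecutive layers in some direction $e_i$. Hence one of them joins layers $c$ and $c+1$, where layer $c$ has at most $3n^{1-1/(2d)}$ vertices. Open a slab of width $2\ell+1$ there. Erase the path, from the chosen end back to the middle of the first rod met.

Next take $j\ne i$. Open a slab of width one after every $\ell$th layer of the box in direction $e_j$. Choose the residue class so that these layers contain at most $2n/\ell$ vertices. All these operations change the length, $U$, and the sides of the box by $o(n)$.

Intersect the wide slab with the plane through the end spanned by $e_i$ and $e_j$. This is a strip of $2\ell+1$ columns, and the end lies in the middle column. Every row above the end is either empty or filled by a rod. Among any $\ell+1$ consecutive rows, at least one is empty.

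*Moving the end.* Extend the end by a step $e_j$. If the new row is empty, continue along it to the middle column.

If the row is a rod, we have created a vertex of degree three. Delete one of the two rod edges at this vertex. If a cycle has been created, delete the one lying on the cycle; otherwise delete either. The graph is again a union of disjoint paths. The chosen end has moved up one row and sideways by one column, and the other ends are unchanged.

At most $\ell$ rods occur in succession, so the end never leaves the strip. We repeat until it reaches the boundary of the box. The edges added and deleted during this motion form one lattice path, of length at most three times the height of the box.

*Closing and counting.* After treating at most $2q$ ends, extend every end by one step out of the box. At most $q-1$ joining operations and one closing then give a polygon. Each route has length at most $C\delta n/q$.

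In total, the length and $U$ have changed by at most $C\delta n+o(n)$. To recover the tuple, it suffices to specify the slabs, the erased pieces, the motions of the ends and the routes, together with a translation and the order and orientations of the paths. There are at most $e^{C\delta n+o(n)}$ possibilities. So the sum is at most $e^{nF+C\delta n+o(n)}$. □

PROOF OF THEOREM 4. Let $H(\eta)$ be $-\beta$ times the number of adjacent pairs of sites at which steps of $\eta$ are located. It satisfies $(A_1)$ and $(A_2)$. On tuples with a bounded number of paths, it differs from $-\beta U$ by a bounded amount.

Fix $\varepsilon>0$ and $\phi\in\Phi$. At a regular point $x$, let $2\alpha(x)$ be the $\delta$ of Lemma 6.1 for $\mathbf v_\phi(x)$. Elsewhere, let $2\alpha(x)$ be the $\delta$ of Lemma 6.2. Apply Lemmas 4.3 and 4.4, with $\Gamma$ the set of self-avoiding paths counted in $Z_n(\phi,\delta_\phi)$ for a sufficiently small $\delta_\phi$.

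Each $\gamma^j$ consists of disjoint self-avoiding paths. So, for large $n$, the $j$th factor of (7) is at most a constant times $e^{nT_j(F+\varepsilon)}$. Since $1-2\varepsilon\le\sum_jT_j\le1$,

$$\sum_{\gamma\in\Gamma}e^{\beta U(\gamma)}\le e^{n(F+C\varepsilon)},$$

where $C$ does not depend on $\phi$. Finitely many of the open balls with centres $\phi$ and radii $\delta_\phi$ cover $\Phi$. Hence $\limsup n^{-1}\log c_n\le F+C\varepsilon$, and we let $\varepsilon\to0$. □
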